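\documentclass[oneside,reqno]{amsart}
\usepackage[totalheight=22.5cm,totalwidth=16cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\newtheorem{quest}[theo]{Question}

\newcommand{\Gl}{\operatorname{GL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Loc}{\operatorname{Loc}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fp}{\overline{\mathbb{F}}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\cc}{\mathfrak{c}}
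\newcommand{\LL}{\mathbb{L}}
\newcommand{\piar}{\pi^{\mathrm{ar}}}

\title[Independence of $\ell$ for local systems on curves]{Independence of $\ell$ for local systems on curves over algebraically closed fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Deligne's companion conjecture, proved for curves by L.~Lafforgue, matches the irreducible $\ell$-adic local systems with finite determinant on a curve over a finite field with the $\ell'$-adic ones. We extend this correspondence to local systems that have no Frobenius structure: For a smooth curve over any algebraically closed field and odd primes $\ell,\ell'$ different from the characteristic, the tannakian categories of all $\ell$-adic and of all $\ell'$-adic local systems are equivalent. The equivalence preserves wild ramification and, over $\Fp$, it is compatible with companions. As an application, the spectral side of the restricted geometric Langlands correspondence does not depend on the odd prime $\ell$.
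\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X_0$ be a smooth curve over a finite field of characteristic $p$ and let $\ell,\ell'$ be primes different from $p$. We identify $\overline{\Q}_\ell$ and $\overline{\Q}_{\ell'}$, in an arbitrary way, with one abstract field $C$. The \emph{companion correspondence} attaches to every irreducible $\ell$-adic local system on $X_0$ with determinant of finite order an $\ell'$-adic local system with the same characteristic polynomials of Frobenius. It was conjectured by P.~Deligne (\cite[1.2.10]{De80}) and established by L.~Lafforgue (\cite[Th\'eor\`eme VII.6]{Laf}).

The correspondence is arithmetic in nature, since Frobenius elements are needed to state it. However, one can ask for independence of $\ell$ without mentioning them. Let $X$ be a smooth connected curve over an algebraically closed field $k$ of characteristic $p\geq 0$, with \'etale fundamental group $\pi$. Let $\Loc_\ell(X)$ be the category of all lisse $\overline{\Q}_\ell$-sheaves on $X$, i.e., of all continuous finite dimensional $\overline{\Q}_\ell$-representations of $\pi$.

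\begin{quest}\label{quest}
Are $\Loc_\ell(X)$ and $\Loc_{\ell'}(X)$ equivalent as tannakian categories over $C$?
\end{quest}

In group theoretic terms, we would like to know if the tannakian group $\Pi_\ell$ of $\Loc_\ell(X)$ depends on $\ell$. Several quotients of $\Pi_\ell$ are known not to. The group of connected components is $\pi$, and the maximal prounipotent quotient has the usual presentation (see \cite{CL} for finer results on this quotient). Over a finite field, C.~Chin (\cite{Chi}) proved that companions have isomorphic connected monodromy groups. The strongest result is due to V.~Drinfeld (\cite{Dr18}): The prosemisimple completion of the fundamental group of a smooth variety over a finite field is independent of $\ell$. For $k=\Fp$, this concerns only the countably many irreducible local systems on $X$ that descend to a finite field, whereas there are in general continuum many. To our knowledge, Question~\ref{quest} has been open, in positive characteristic, for all affine curves and all curves of genus at least two.

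In this article we answer the question for all curves and all odd primes.

\begin{theo}[Theorem \ref{theo: main}]\label{theo: intro}
Let $X$ be a smooth connected curve over an algebraically closed field $k$ of characteristic $p\geq 0$ and let $\ell,\ell'\neq p$ be odd primes. There is a $C$-linear tensor equivalence $\Psi\colon\Loc_\ell(X)\to\Loc_{\ell'}(X)$ with the following properties.
\begin{enumerate}[(i)]
\item It is the identity on representations of $\pi$ with finite image.
\item For every $V$ and every point at infinity, $V$ and $\Psi(V)$ are isomorphic as representations of the wild inertia group.
\item Suppose $k=\Fp$. If $V_0$ is an irreducible $\ell$-adic local system with determinant of finite order on a model of $X$ over a finite field and $V_0'$ is its companion, then $\Psi(V_0|_X)\cong V_0'|_X$.
\end{enumerate}
\end{theo}

The prime $2$ is excluded only because we use de Jong's conjecture (\cite{dJ}), which D.~Gaitsgory proved for odd $\ell$ (\cite{Gai}). One consequence of Theorem~\ref{theo: intro} is that the stack of local systems with restricted variation of \cite{AGKRRV} does not depend on $\ell$ (Corollary~\ref{cor: Langlands}). By the work of Gaitsgory and S.~Raskin (\cite{GR}), the same then holds for the category of automorphic sheaves with nilpotent singular support for $\Gl_n$.

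One should not expect $\Psi$ to be canonical. For instance, the tame rank one local systems on $\mathbb{G}_m$ form the direct sum of a torsion group and a $\Q$-vector space of dimension $\cc=2^{\aleph_0}$. Condition (i) determines $\Psi$ on the torsion group, but nothing singles out an identification of the vector spaces. There is a second, more serious difficulty. In positive characteristic no topological model of $\pi$ is available, and there are rigid wildly ramified local systems, such as Kloosterman sheaves. For an equivalence to exist, the rigid objects of each kind must occur in the same number for $\ell$ and for $\ell'$.

We compare $\Pi_\ell$ and $\Pi_{\ell'}$ through the embedding problems that they solve. This technique is classical for profinite groups. For proalgebraic groups, in combination with specialization of the solutions, it was used by J.~Bell and M.~Wibmer (\cite{BW}) to obtain a non-canonical Riemann--Hilbert correspondence over countable fields. The main ingredient of our proof is the following statement about embedding problems with local conditions.

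\begin{theo}[Theorem \ref{theo: transfer}]\label{theo: transfer intro}
Let $\ell$ be odd, let $G$ be an algebraic group over $C$ with semisimple identity component $G^o$ and let $\rho\colon\pi\to G(C)$ be an $\ell$-adically continuous homomorphism with Zariski dense image. Then there is an $\ell'$-adically continuous homomorphism $\rho'\colon\pi\to G(C)$ with Zariski dense image such that $\rho\equiv\rho'$ modulo $G^o$ and such that $\rho(w)$ and $\rho'(w)$ are $G^o$-conjugate for every $w$ in a wild inertia group.
\end{theo}

To prove this, we specialize to $k=\Fp$, deform $\rho$ to a homomorphism that is periodic under Frobenius and pass to its companion. The idea of producing periodic points from de Jong's conjecture goes back to \cite{dJ} and \cite{Dr01}, and J.~de Jong and H.~Esnault (\cite{dJE}) combined it with companions to study complex varieties. We cannot choose $\ell$ and so we have no control over the reduction of $\rho$. What we need is an instance of the strong density conjecture of Esnault and M.~Kerz (\cite{EK}), who proved the weak conjecture on curves for absolutely irreducible reduction. We prove the required instance in Proposition~\ref{prop: periodic}.

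The article is organized as follows. In Section~\ref{sec: structure} we reduce Theorem~\ref{theo: intro} to counting the simple factors of the reductive quotient of $\Pi_\ell$. Section~\ref{sec: periodic} produces periodic representations and Section~\ref{sec: transfer} contains the proof of Theorem~\ref{theo: transfer intro}. In Section~\ref{sec: counting} we count the factors and derive the main results.

\medskip

{\bf Notation:} The symbols $k$, $p$, $X$, $\pi$ and $C$ keep the above meaning, and $\ell,\ell'$ are primes different from $p$. We assume $X\neq\mathbb{P}^1$, since otherwise $\pi=1$. A proalgebraic group is an affine group scheme over $C$ and a quotient map is a faithfully flat morphism. Semisimple and reductive groups need not be connected. We write $D(M)$ for the diagonalizable group with character group $M$.

Let $\Gamma$ be a profinite group and $G$ a proalgebraic group. A homomorphism $\Gamma\to G(C)$ is \emph{$\ell$-adic} if its image in every algebraic quotient of $G$ is continuous for the topology of $C=\overline{\Q}_\ell$. It is \emph{dense} if it has Zariski dense image. The universal $\ell$-adic homomorphism is $\Gamma\to\Pi_\ell(\Gamma)(C)$, so that $\Pi_\ell=\Pi_\ell(\pi)$. The letter $E$ denotes a finite extension of $\Q_\ell$ in $C$, with ring of integers $\cO$. Every $\ell$-adic homomorphism to $\Gl_n(C)$ takes values in some $\Gl_n(E)$ and preserves a lattice. Finite generation of profinite groups is meant topologically.

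\section{The $\ell$-adic fundamental group of a curve}\label{sec: structure}

In this section we split $\Pi_\ell$ into a semisimple, a toric and a unipotent part, and we deal with the last two.

\subsection{Wild elements and cohomology}
An element of $\pi$ is \emph{wild} if it is $1$ or lies in the image of some wild inertia group at a point at infinity. The set of wild elements is stable under conjugation. If $p=0$ or $X$ is projective, it is $\{1\}$.

We use the following standard facts. The tame fundamental group of a smooth curve is finitely generated (\cite[XIII, 2.12]{SGA1}). For an $\ell$-adic representation of $\pi$, a stable lattice in it, or a finite quotient of such a lattice, the continuous cohomology of $\pi$ is the \'etale cohomology of $X$. It is finitely generated over the coefficients and vanishes above degree two. It vanishes in degree two if $X$ is affine and it satisfies Poincar\'e duality if $X$ is projective.

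\begin{lemma}\label{lemma: GOS}
Let $V$ be a semisimple $\ell$-adic and $V'$ a semisimple $\ell'$-adic representation of $\pi$. Assume that $\dim V^\pi=\dim V'^\pi$ and that every wild element has the same trace on $V$ and $V'$. Then $\dim H^1(\pi,V)=\dim H^1(\pi,V')$.
\end{lemma}
\begin{proof}
Wild inertia groups act through finite quotients. So $V$ and $V'$ have the same rank and the same Swan conductors, and hence the same Euler characteristic by the Grothendieck--Ogg--Shafarevich formula. The dimension of $H^2$ is zero if $X$ is affine and $\dim V^\pi$ otherwise.
\end{proof}

\subsection{Marked groups}
The next lemma is well known (cf. \cite[Section 3]{Dr18} and \cite{BLMM}).

\begin{lemma}\label{lemma: structure}
Let $\Gamma$ be a profinite group, $\Pi=\Pi_\ell(\Gamma)$ and $R$ the maximal proreductive quotient of $\Pi$. Then $\Pi/\Pi^o=\Gamma$, and the preimage in $\Pi$ of an open subgroup $\Gamma'$ is $\Pi_\ell(\Gamma')$. Moreover $R^o=T\times\prod_{i\in I}N_i$, where $T$ is a protorus and the $N_i$ are simply connected almost-simple algebraic groups.
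\end{lemma}
\begin{proof}
The finite quotients of $\Pi$ are those of $\Gamma$. Every $\ell$-adic representation of $\Gamma'$ is a direct summand of the restriction of its induction to $\Gamma$. So $\Pi_\ell(\Gamma')\to\Pi$ is a closed embedding. Its image has finite index and maps onto $\Gamma'$. This gives the first two claims.

The adjoint group of $R^o$ is a product of simple groups $\overline{N}_i$. Let $N_i$ be the simply connected cover of $\overline{N}_i$. The morphism $\Pi^o\to\overline{N}_i$ comes from an $\ell$-adic homomorphism $\Gamma'\to\overline{N}_i(E)$ with $\Gamma'$ open. As $N_i(E)\to\overline{N}_i(E)$ is a local isomorphism, this homomorphism lifts to $N_i$ after shrinking $\Gamma'$. We obtain a quotient map $R^o\to\prod N_i$ with central kernel $T$. By simple connectedness, it restricts to an isomorphism on the derived group of $R^o$.
\end{proof}

Note that a quotient map from $R^o$ to a simply connected almost-simple group is the projection to one $N_i$ followed by an isomorphism.

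\begin{defi}
A \emph{marked group} is a proalgebraic group $G$ with an identification $G/G^o=\pi$ and, for every wild $w\in\pi$, a $G^o(C)$-conjugacy class $[w]\subseteq G(C)$ lying over $w$. A morphism of marked groups is a morphism over $\pi$ that maps $[w]$ into $[w]$ for all wild $w$.
\end{defi}

The group $\Pi_\ell$ is marked by the classes of the images of the wild elements. A quotient of a marked group $G$ by a normal closed subgroup contained in $G^o$ is marked, and so is the fibre product over $\pi$ of any family of marked groups.

Let $R_\ell$ be the maximal proreductive quotient of $\Pi_\ell$ and write $R_\ell^o=T\times\prod_{i\in I}N_i$. The group $\pi$ acts on $I$ with finite orbits. Let $\cA_\ell$ be the set of orbits and put
\[
R_\ell^{\mathrm{tor}}=R_\ell\Big/\prod_{i\in I}N_i,\qquad G_\alpha=R_\ell\Big/\Big(T\times\prod_{i\notin\alpha}N_i\Big)\quad(\alpha\in\cA_\ell).
\]
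Comparing identity components, we see that
\begin{equation}\label{eq: product}
\text{the marked group $R_\ell$ is the fibre product over $\pi$ of $R_\ell^{\mathrm{tor}}$ and all the $G_\alpha$.}
\end{equation}

\subsection{The toric part}

\begin{prop}\label{prop: torus}
The marked groups $R_\ell^{\mathrm{tor}}$ and $R_{\ell'}^{\mathrm{tor}}$ are isomorphic.
\end{prop}
\begin{proof}
By Lemma~\ref{lemma: structure}, the character group $M$ of $T$ is the direct limit of the groups of $\ell$-adic characters of the open normal subgroups $\pi'$ of $\pi$. The $\ell$-adic logarithm identifies $M$ with $\varinjlim H^1(\pi',C)$. Thus $M$ is a $\Q$-vector space on which $\pi$ acts with open stabilizers. It is therefore a direct sum of irreducible $\Q$-representations with finite image. If $W$ is any such representation and $W^\vee=\Hom_\Q(W,C)$, the inflation-restriction sequence gives
\[
\Hom_\pi(W,M)=H^1(\pi,W^\vee).
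\]
So the multiplicity of $W$ in $M$ is $0$ if this $C$-vector space vanishes and $\cc$ otherwise. By Lemma~\ref{lemma: GOS}, the $\pi$-module $M$ does not depend on $\ell$.

It remains to identify $R_\ell^{\mathrm{tor}}$ with $D(M)\rtimes\pi$, marked by the classes of the elements $(1,w)$. As $C^\times$ is divisible, there is a homomorphism $\operatorname{Exp}\colon C\to C^\times$ that agrees with the $\ell$-adic exponential series near $0$. For each summand $W$ of $M$, let $c\colon\pi\to W^\vee$ be a cocycle representing the inclusion $W\subseteq M$. Then
\[
\pi\to D(W)(C)\rtimes\pi,\quad g\mapsto(\operatorname{Exp}\circ\, c(g),g)
\]
is an $\ell$-adic homomorphism. It induces a morphism $R_\ell^{\mathrm{tor}}\to D(W)\rtimes\pi$ whose restriction to $T$ is dual to $W\subseteq M$. This morphism respects the markings, because $c$ is a coboundary on every pro-$p$ subgroup. The fibre product of these morphisms, over all summands $W$, is the required isomorphism.
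\end{proof}

\subsection{The unipotent part}
Presentations like the one in the next proof are familiar from the theory of relative completions (cf. \cite{Hai} and \cite{Pri}).

\begin{prop}\label{prop: unipotent}
Every isomorphism $R_\ell\to R_{\ell'}$ of marked groups lifts to an isomorphism $\Pi_\ell\to\Pi_{\ell'}$ of proalgebraic groups.
\end{prop}
\begin{proof}
Write $\Pi=\Pi_\ell$ and $R=R_\ell$, and let $V$ run through the irreducible representations of $R$. By Lemma~\ref{lemma: GOS}, it suffices to show that $\Pi\to R$ is determined by $R$ and the numbers $\dim H^1(\pi,V)$.

The restriction map $H^i(\Pi,V)\to H^i(\pi,V)$ is bijective for $i=1$, as both sides classify extensions in $\Loc_\ell(X)$. It is injective for $i=2$. Indeed, if the class of an extension $\widetilde{\Pi}$ of $\Pi$ by the vector group $V$ restricts to zero, then $\pi\to\Pi(C)$ has an $\ell$-adic lift to $\widetilde{\Pi}(C)$, and this lift induces a splitting.

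We have a Levi decomposition $\Pi=U\rtimes R$ with $U$ prounipotent (\cite{HM}). Let $\uu=\Lie(U)$. Then $H^i(\Pi,V)=(H^i(\uu)\otimes V)^R$, compatibly with cup products, where $H^i(\uu)$ is continuous Lie algebra cohomology. In particular,
\[
H^1(\uu)=\bigoplus_V H^1(\pi,V)\otimes V^*
\]
has finite dimensional isotypic components and is determined by our data. So is its dual $Q$, the abelianization of $\uu$. Below, all constructions with $Q$ are completed and all maps are continuous. Projective limits of finite dimensional $R$-modules are products of irreducible modules, and surjections between them split.

Let $\LL=\prod_{n\geq1}\LL_n$ be the free pronilpotent Lie algebra on $\LL_1=Q$. An equivariant section of $\uu\to Q$ gives an equivariant surjection $\LL\to\uu$, whose kernel $\mathfrak r$ lies in degrees at least two. By the five term exact sequence, $H^2(\uu)$ is dual to $\mathfrak r/[\LL,\mathfrak r]$, and the cup product on $H^1(\uu)$ is, up to sign, dual to the projection $\mathfrak r\to\LL_2=\wedge^2Q$. If $X$ is affine, then $H^2(\uu)=0$, so $\uu=\LL$ and we are done.

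Let $X$ be projective. By Poincar\'e duality, $H^2(\uu)$ is the trivial one dimensional module. So $\mathfrak r$ is generated as a closed ideal by one $R$-invariant element $r$. Its quadratic term $\omega$ is an invariant alternating form on $H^1(\uu)$ that pairs the $V$- and $V^*$-isotypic components perfectly. Any two such forms $\omega,\omega'$ differ by an $R$-automorphism. To see this, write $\omega'(x,y)=\omega(ax,y)$ with $a$ self-adjoint, and choose, on the sum of the $V$- and $V^*$-isotypic components, a square root $b$ of $a$ that is a polynomial in $a$. Then $\omega'(x,y)=\omega(bx,by)$.

It thus suffices to find an equivariant automorphism of $\LL$ that maps $r$ to $\omega$. For every product $M$ of irreducible $R$-modules, the map
\[
\Hom_R(Q,M)\to(Q\otimes M)^R,\quad f\mapsto(1\otimes f)(\omega)
\]
is bijective. For irreducible $M$ this is the perfectness of $\omega$, and both sides commute with products. Suppose $r\equiv\omega+r_{n+1}$ modulo degrees greater than $n+1$, with $n\geq2$ and $r_{n+1}\in\LL_{n+1}^R$. For $f\in\Hom_R(Q,\LL_n)$, the automorphism of $\LL$ given by $x\mapsto x+f(x)$ on $Q$ changes $r_{n+1}$ by the image of $(1\otimes f)(\omega)$ under the bracket. Since the bracket $(Q\otimes\LL_n)^R\to\LL_{n+1}^R$ is surjective, we can remove $r_{n+1}$. The composition of these automorphisms, for $n=2,3,\ldots$, converges.
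\end{proof}

\section{Periodic representations}\label{sec: periodic}

In this section we find periodic points in the closure of a Frobenius orbit. The closure may be singular, and we begin with the commutative algebra that handles this.

\subsection{Automorphisms of complete local domains}
We need the following consequence of the annihilation theorems for local cohomology of P.~Roberts and P.~Schenzel (see \cite[Section 8.1]{BH}). In a complete Noetherian local domain $A$ of dimension $s+1$, there is an element $c\neq0$ such that
\begin{equation}\label{eq: colon}
c\cdot\big((y_1,\ldots,y_s):y_{s+1}\big)\subseteq(y_1,\ldots,y_s)
\end{equation}
for every system of parameters $y_1,\ldots,y_{s+1}$.

\begin{lemma}\label{lemma: commutative algebra}
Let $A\supseteq\cO$ be a complete Noetherian local domain with the same residue field as $\cO$ and let $\Phi$ be an $\cO$-automorphism of $A$. Let $I_m$ be the ideal generated by all $\Phi^m(a)-a$. Assume that, for all $m\geq 1$,
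\begin{enumerate}[(a)]
\item $A/(I_m+\ell A)$ is finite, and
\item $(A/I_m)[1/\ell]$ is reduced.
\end{enumerate}
Then, for every non-zero $f\in A$, there are an $m\geq1$ and an $\cO$-algebra morphism $A/I_m\to C$ that does not vanish on $f$.
\end{lemma}
\begin{proof}
Choose a system of parameters $\ell,x_1,\ldots,x_s$. Then $A$ is finite and generically \'etale over $P=\cO[[x_1,\ldots,x_s]]$, so some non-zero $\delta\in A$ annihilates $\Omega_{A/P}$. Let $c$ be as in \eqref{eq: colon} and let $z_1,\ldots,z_r$ generate the maximal ideal $\mathfrak m$. Suppose that all the morphisms in question vanish on $f$. We will show that $c\delta^rf\in I_m$ for all $m$. As $\Phi$ has finite order on each $A/\mathfrak m^j$, we have $\bigcap_mI_m=0$, so this yields $f=0$.

Fix $m$ and set $I=I_m\subseteq\mathfrak m$ and $\Delta=\Phi^m-1$. The map $\Delta\colon A\to I/I^2$ is an $\cO$-derivation whose image generates $I/I^2$. Like every derivation into a finitely generated module, it is $\mathfrak m$-adically continuous. So $I$ is generated by $\Delta z_1,\ldots,\Delta z_r$.

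By (a), the only prime ideal containing $\ell$ and $I^2$ is $\mathfrak m$. By prime avoidance for cosets, we can therefore choose successively $y_i\in\Delta x_i+I^2$ outside the minimal primes of $(\ell,y_1,\ldots,y_{i-1})$, for $i=1,\ldots,s$. Then $y_1,\ldots,y_s,\ell$ is a system of parameters. Put $J=(y_1,\ldots,y_s)\subseteq I$. The derivation $\Delta\colon A\to I/(I^2+J)$ vanishes on $P$, whence $\delta I\subseteq I^2+J$. The determinant trick, applied to the module $I/J$, gives an element $u\in\delta^r+I$ with $uI\subseteq J$.

By (a) and (b), the ring $(A/I)[1/\ell]$ is a finite, possibly empty, product of finite extensions of $E$. So our assumption on $f$ means that $\ell^Nf\in I$ for some $N\geq1$. Then $\ell^Nuf\in J$, and \eqref{eq: colon} gives $cuf\in J$. Thus $c\delta^rf\in I$.
\end{proof}

\subsection{Frobenius orbits}\label{subsec: Frobenius}
In this subsection $k=\Fp$. We fix a model $X_0$ of $X$ over a finite field and write $\piar$ for its fundamental group. Let $\phi\in\piar$ be a positive power of a geometric Frobenius element at a closed point. For a representation $\sigma$ of $\pi$, put $\sigma^\phi(g)=\sigma(\phi g\phi^{-1})$. We call $\sigma$ \emph{periodic} if $\sigma^{\phi^m}\cong\sigma$ for some $m\geq1$. The group $\pi\rtimes\phi^{m\Z}$ is the Weil group of $X$ over some finite field, and its closure in $\piar$ is the corresponding fundamental group. Every finite quotient of $\pi$ is centralized by some power of $\phi$.

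\begin{theo}[de Jong's conjecture, \cite{Gai}]\label{theo: de Jong}
Let $F$ be a local field of odd characteristic $\ell\neq p$. Every continuous representation over $F$ of the fundamental group of a smooth curve over a finite field of characteristic $p$ has finite image on the geometric fundamental group.
\end{theo}

\begin{lemma}\label{lemma: extend}
Let $F$ be a non-archimedean local field and let $\sigma\colon\pi\to\Gl_n(F)$ be continuous, absolutely irreducible and periodic. Then $\pi\to\operatorname{PGL}_n(F)$ extends continuously to an open subgroup of $\piar$. If $F$ has odd characteristic $\ell\neq p$, then $\sigma(\pi)$ is finite.
\end{lemma}
\begin{proof}
The trace and the determinant of $\sigma$ are invariant under the closure of some $\pi\rtimes\phi^{m\Z}$. For $h$ in this closure, $\sigma(g)\mapsto\sigma(hgh^{-1})$ therefore defines an automorphism of the matrix algebra, i.e., an element of $\operatorname{PGL}_n(F)$. It depends continuously on $h$, because $\sigma(\pi)$ contains a basis of the matrix algebra. The character $\det\sigma$ also extends, by sending $\phi^m$ to $1$. For the last claim, apply Theorem~\ref{theo: de Jong} to these two extensions.
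\end{proof}

Let $\Gamma$ be a profinite group with generators $\gamma_1,\ldots,\gamma_d$. A representation $\sigma\colon\Gamma\to\Gl_n(C)$ defines a point $[\sigma]$ of $\mathcal M=\Gl_n^d/\!/\Gl_n$. We recall two sets of results.

By \cite{Pro}, the coordinate ring of $\mathcal M$ is generated by the traces of words in $d$ generic invertible matrices and their inverses. Moreover, finitely many words span all words over this ring.

By \cite[Theorem A and Section 3]{Che} (see also \cite[Section 4]{EK}), the continuous determinants of $\Gamma$ that deform the determinant of a given residual representation have a universal deformation ring. It is a complete Noetherian local $\cO$-algebra, topologically generated by the coefficients of the characteristic polynomials of the elements of $\Gamma$. A determinant over an algebraically closed field comes from a unique semisimple representation. For the $C$-points of the universal ring that come from finite extensions of $\cO$, this representation is $\ell$-adic.

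\begin{prop}\label{prop: periodic}
Let $\ell$ be odd, let $\Gamma$ be a finitely generated quotient of $\pi$ on which $\phi$ acts and let $\rho\colon\Gamma\to\Gl_n(\cO)$ be continuous with $\rho^\phi\equiv\rho$ modulo $\ell$. Let $Z\subseteq\mathcal M(C)$ be a constructible set containing $[\rho^{\phi^j}]$ for all $j\in\Z$. Then $[\sigma]\in Z$ for some periodic semisimple $\ell$-adic representation $\sigma$ of $\Gamma$.
\end{prop}
\begin{proof}
Enlarging $E$, we may assume that $Z$ is defined over $E$. Let $\mathcal R$ be the universal deformation ring of the determinant of the reduction of $\rho$. Conjugation by $\phi$ induces an automorphism $\Phi$ of $\mathcal R$. Let $A$ be the image of the morphism $\mathcal R\to\prod_{j\in\Z}\cO$ given by the $\rho^{\phi^j}$. Then $\Phi$ acts on $A$, and $\operatorname{Spec}(A)$ is the closure of the orbit of $\rho$. We replace $\phi$ by a power for which this closure is minimal. The closure is then irreducible, since a further power fixes all its irreducible components. So $A$ is a domain.

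Let $\tau\colon\Gamma\to A$ be the universal trace. It is the trace of a representation over $\prod_j\cO$, so it satisfies all trace identities of $n\times n$ matrices. It therefore defines a morphism $\operatorname{Spec}(A[1/\ell])\to\mathcal M$ over $E$. The preimage of $Z$ is constructible and dense. Hence it contains the locus where some non-zero $f\in A$ does not vanish. It now suffices to verify (a) and (b) of Lemma~\ref{lemma: commutative algebra}.

\medskip

{\bf Condition (a).} If (a) fails, there is a prime $\mathfrak p\supseteq I_m+\ell A$ with $\dim(A/\mathfrak p)=1$. The field of fractions $F$ of $A/\mathfrak p$ is a local field of characteristic $\ell$. Over $\overline F$, the universal determinant comes from a semisimple representation $\sigma=\bigoplus\sigma_i^{\oplus m_i}$, with pairwise non-isomorphic irreducible $\sigma_i$. By uniqueness $\sigma^{\phi^m}\cong\sigma$, so the $\sigma_i$ are periodic.

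We check that they are continuous. Choose $y\in\overline F[\Gamma]$ such that $\sigma_i(y)$ is the matrix unit $e_{ba}$ and $\sigma_j(y)=0$ for $j\neq i$. Then
\[
\det\big(1+t\sigma(gy)\big)=\big(1+t\sigma_i(g)_{ab}\big)^{m_i}.
\]
By Amitsur's formula (\cite[Section 1]{Che}), the coefficients on the left are continuous functions of $g$ with values in a finite extension of $F$. If $\ell^e$ exactly divides $m_i$, the coefficient of $t^{\ell^e}$ shows that the same holds for $\sigma_i(g)_{ab}^{\ell^e}$, and hence for $\sigma_i(g)_{ab}$.

By Lemma~\ref{lemma: extend}, the group $\sigma(\Gamma)$ is finite. So the coefficients of the characteristic polynomials lie in the finite field of constants of $F$. As they generate $A/\mathfrak p$ topologically over $\cO$, this ring is finite, a contradiction.

\medskip

{\bf Condition (b).} We use a weight argument (cf. \cite{Lit}). By (a), the ring $A/I_m$ is finite over $\cO$. So it suffices to show that every $\cO$-algebra morphism $\psi\colon A/I_m\to C[\varepsilon]/(\varepsilon^2)$ has image in $C$. Write $\psi\tau=\tau_0+\varepsilon\tau_1$. By Newton's identities, it is enough to prove $\tau_1=0$.

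The functions $\tau_0,\tau_1$ are continuous, central and invariant under $\phi^m$. Their translates by words in the $\gamma_i^{\pm1}$ span a finite dimensional space $\mathcal F$, because finitely many words span all words over $A[1/\ell]$. By continuity, $\mathcal F$ contains all their translates. Thus $B=C[\Gamma]/\mathcal F^\perp$ is a finite dimensional algebra, $\Gamma\to B^\times$ is $\ell$-adic, and $\phi^m$ acts on $B$ by an algebra automorphism. Letting $\pi$ act by left multiplication, we view $B$ as a representation of $\pi\rtimes\phi^{m\Z}$, i.e., as a lisse Weil sheaf.

Fix an isomorphism $C\cong\mathbb C$. Every irreducible lisse Weil sheaf on a smooth curve is pure, by \cite[Th\'eor\`eme VII.6]{Laf} and twisting. By \cite[Th\'eor\`eme 3.4.1]{De80}, the part of $B$ of integral weights is a direct summand, and it has an increasing weight filtration $W_\bullet$ by lisse subsheaves whose graded pieces are semisimple representations of $\pi$. The element $1\in B$ is fixed by $\phi^m$, so it lies in $W_0$. Since it generates $B$ under $\pi$, we have $B=W_0$. As $B/W_{-1}$ is a semisimple $B$-module, the radical $J$ of $B$ is contained in $W_{-1}$. Therefore $\phi^m-1$ is invertible on $J$. It follows that $\tau_0$ and $\tau_1$ vanish on the ideal $J$, so $J=0$.

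Thus $B$ is a product of matrix algebras. For an idempotent $e\in B$, put $t=\tau_0(e)+\varepsilon\tau_1(e)$. The fundamental multilinear trace identity of $n\times n$ matrices, evaluated at $(e,\ldots,e)$, reads $t(t-1)\cdots(t-n)=0$. Hence $\tau_1(e)=0$. A central linear form on $B$ that vanishes on all idempotents is zero.
\end{proof}

\section{Embedding problems under change of $\ell$}\label{sec: transfer}

In this section we prove Theorem~\ref{theo: transfer intro}. After some preparation, we treat periodic homomorphisms, then the case $k=\Fp$ and finally the general case. Throughout, $G$ is a semisimple algebraic group.

\subsection{Similar homomorphisms}\label{subsec: similar}

\begin{defi}
Two homomorphisms $\rho,\rho'\colon\pi\to G(C)$ are \emph{similar} if they agree modulo $G^o$ and $\rho(w)$ is $G^o(C)$-conjugate to $\rho'(w)$ for every wild $w$.
\end{defi}

The following lemma is known (cf. \cite[Theorem 4.1]{BGGT}), and we include the short proof.

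\begin{lemma}\label{lemma: open}
The tuples in $G^d$ that generate a Zariski dense subgroup form an open set.
\end{lemma}
\begin{proof}
Fixing the image of the tuple in $(G/G^o)^d$ and passing to Schreier generators, we may assume that $G$ is connected. By Jordan's theorem, there is a $j\geq1$ such that $[a^j,b^j]=1$ in every finite subgroup of every simple quotient of $G$. Consider the following open conditions on the subgroup $H$ generated by a tuple: $\Ad(H)$ and $\Ad(G)$ have the same linear span, and the image of $H$ in each simple quotient violates the law $[a^j,b^j]=1$. They hold if $H$ is dense. Conversely, they imply that the Lie algebra of the closure of $H$ is an ideal with non-zero projection to every simple factor of $\Lie(G)$.
\end{proof}

Let $\rho\colon\pi\to G(C)$ be dense and $\ell$-adic. Choose an embedding $G\subseteq\Gl_n$ defined over some $E$, such that $\rho(\pi)$ lies in $K=G(E)\cap\Gl_n(\cO)$. Let $K_m\subseteq K$ be the kernel of reduction modulo $\ell^m$ and fix $m_0\geq2$ with $K_{m_0}\subseteq G^o(E)$. Let $Y\to X$ be the Galois cover that corresponds to $\rho^{-1}(K_{m_0})$, and let $H$ be its Galois group. We have quotients
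\begin{equation}\label{eq: quotients}
\pi\twoheadrightarrow\pi^t\twoheadrightarrow\Gamma\twoheadrightarrow H,
\end{equation}
where $\pi^t$ is the extension of $H$ by the tame fundamental group of $Y$, and $\Gamma$ is the extension of $H$ by the maximal pro-$\ell$ quotient of $\pi_1(Y)$. Both are finitely generated, and $\rho$ factors through $\Gamma$. In particular, $\rho$ kills the wild elements that lie in $\pi_1(Y)$. Hence every $\ell$-adic or $\ell'$-adic homomorphism similar to $\rho$ factors through $\pi^t$.

\begin{lemma}\label{lemma: nearby}
For $m$ large, every continuous homomorphism $\sigma\colon\pi\to K$ with $\sigma\equiv\rho$ modulo $K_m$ factors through $\Gamma$, is dense and is similar to $\rho$.
\end{lemma}
\begin{proof}
For $m\geq m_0$, the homomorphism $\sigma$ factors through $\Gamma$, as $K_{m_0}$ is a pro-$\ell$ group. Density follows from Lemma~\ref{lemma: open}, applied to generators of $\Gamma$. If $w$ is wild, then $\rho(w)$ and $\sigma(w)$ have finite order prime to $\ell$ and agree modulo $K_m$. They are $K_m$-conjugate by the Schur--Zassenhaus theorem.
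\end{proof}

\subsection{The periodic case}
Let $k=\Fp$, with the notation of Section~\ref{subsec: Frobenius}. Let $\Sigma_\ell$ be the maximal prosemisimple quotient of $\Pi_\ell(\piar)$. Its irreducible representations are the irreducible $\ell$-adic local systems on $X_0$ with determinant of finite order (\cite[Section 1]{Dr18}). By \cite{Laf} they correspond to cuspidal automorphic representations, so there are only countably many, and each has its Frobenius traces in a number field. The same applies to the open subgroups of $\Sigma_\ell$, which belong to the finite \'etale covers of $X_0$.

\begin{theo}[{\cite[Theorem 1.4.1]{Dr18}}]\label{theo: Drinfeld}
There is an isomorphism $\Sigma_\ell\cong\Sigma_{\ell'}$ over $\piar$ such that corresponding representations of corresponding open subgroups have the same characteristic polynomials of Frobenius.
\end{theo}

Let $S_\ell\subseteq\Sigma_\ell$ be the preimage of $\pi$. It is a marked group.

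\begin{prop}\label{prop: arithmetic}\mbox{}
\begin{enumerate}[(i)]
\item The natural morphism $R_\ell\to S_\ell$ identifies $S_\ell$ with the fibre product over $\pi$ of the $G_\alpha$, for $\alpha$ in a countable subset $\cA_\ell^{\mathrm{ar}}$ of $\cA_\ell$.
\item Theorem~\ref{theo: Drinfeld} induces an isomorphism $S_\ell\cong S_{\ell'}$ of marked groups.
\item If $\sigma\colon\pi\to G(C)\subseteq\Gl_n(C)$ is $\ell$-adic, dense in $G$ and periodic as a representation, then $\Pi_\ell\to G$ factors through $S_\ell$.
\end{enumerate}
\end{prop}
\begin{proof}
(i) The image of $\Pi_\ell$ in $\Sigma_\ell$ is normal with commutative quotient. It therefore contains $\Sigma_\ell^o$ and equals $S_\ell$. By Lemma~\ref{lemma: structure}, the group $\Sigma_\ell^o$ is a product of simply connected almost-simple groups, so $R_\ell^o\to\Sigma_\ell^o$ is the projection to a product of some of the $N_i$. There are countably many of these, as $\Sigma_\ell$ has countably many irreducible representations.

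(ii) Let $w$ be wild. Let $g,g'$ be its $\ell$-adic and $\ell'$-adic images in an algebraic quotient $L$ of $\Sigma_\ell\cong\Sigma_{\ell'}$. They have finite order and lie in the same component of $L$. A representation of $L_1=\langle g\rangle L^o$ gives two local systems with the same characteristic polynomials of Frobenius on a finite \'etale cover of $X_0$, and $w$ lies in an inertia group of this cover. By \cite[Th\'eor\`eme 9.8]{De73}, two such local systems have the same traces on the local Weil groups at all points at infinity. So $g$ and $g'$ have the same trace in every representation of $L_1$.

The characters of a reductive group span its class functions. These separate the closed conjugacy classes, and semisimple classes are closed. Thus $g$ and $g'$ are conjugate under $L_1$, and hence under $L^o$. It follows that the two markings agree on each $G_\alpha$ with $\alpha\in\cA_\ell^{\mathrm{ar}}$. So they agree on the fibre product.

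(iii) The irreducible constituents of $\sigma$ are periodic. Let $V$ be one of them and let $L_1\subseteq\operatorname{PGL}(V)$ be the image of $G$. Let $L$ be the Zariski closure of the image of the extension provided by Lemma~\ref{lemma: extend}. Then $L_1$ is normal in $L$, so it acts trivially on $\Lie(L)/\Lie(L_1)$. But $\mathfrak{pgl}(V)$ is a semisimple $L_1$-module without non-zero invariants. So $L^o=L_1^o$ is semisimple, and the extension factors through an open subgroup of $\Sigma_\ell$. Hence the kernel of $\Pi_\ell\to S_\ell$ acts by scalars on every $V$, i.e., it maps to the finite center of $G$. By (i) this kernel is connected, so its image is trivial.
\end{proof}

\subsection{The case $k=\Fp$}

\begin{prop}\label{prop: transfer finite}
Let $k=\Fp$ and let $\ell$ be odd. Every dense $\ell$-adic homomorphism $\rho\colon\pi\to G(C)$ is similar to a dense $\ell'$-adic homomorphism.
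\end{prop}
\begin{proof}
Let $m\geq m_0$ be as in Lemma~\ref{lemma: nearby}. Replace $\phi$ by a power that centralizes $\pi/\rho^{-1}(K_m)$. Then $\phi$ acts on the group $\Gamma$ of \eqref{eq: quotients}, and all the $\rho^{\phi^j}$ are dense and similar to $\rho$.

For each point at infinity choose one wild inertia group. Its image in $\Gamma$ is finite. Let $\gamma_1,\ldots,\gamma_e$ be the elements of these images, and extend them to generators $\gamma_1,\ldots,\gamma_d$ of $\Gamma$. Let $\Omega$ be the set of all $(g_1,\ldots,g_d)\in G(C)^d$ such that
\begin{itemize}
\item $g_i\equiv\rho(\gamma_i)$ modulo $G^o$ for all $i$,
\item $g_i$ is $G^o(C)$-conjugate to $\rho(\gamma_i)$ for $i\leq e$, and
\item $g_1,\ldots,g_d$ generate a dense subgroup of $G$.
\end{itemize}
By Lemma~\ref{lemma: open} and Chevalley's theorem, the image $Z$ of $\Omega$ in $\mathcal M(C)$ is constructible. It contains all $[\rho^{\phi^j}]$. Proposition~\ref{prop: periodic} gives a periodic semisimple $\ell$-adic representation $\sigma$ of $\Gamma$ with $[\sigma]\in Z$.

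The tuple $(\sigma(\gamma_i))_i$ and the tuples in $\Omega$ define semisimple representations of the free group, and these are determined up to conjugacy by their points in $\mathcal M$. After conjugation in $\Gl_n(C)$, we may thus assume $(\sigma(\gamma_i))_i\in\Omega$. By continuity, $\sigma$ takes values in $G(C)$ and agrees with $\rho$ modulo $G^o$. It is dense. It is similar to $\rho$, because the image in $\Gamma$ of any wild element is trivial or conjugate to one of $\gamma_1,\ldots,\gamma_e$.

By Proposition~\ref{prop: arithmetic}, $\sigma$ comes from a quotient map $S_\ell\to G$, and the composition $\pi\to S_{\ell'}(C)\cong S_\ell(C)\to G(C)$ is $\ell'$-adic, dense and similar to $\sigma$.
\end{proof}

\subsection{The general case}

\begin{theo}\label{theo: transfer}
Let $k$ be any algebraically closed field and let $\ell$ be odd. Every dense $\ell$-adic homomorphism $\rho$ from $\pi$ to a semisimple algebraic group $G$ is similar to a dense $\ell'$-adic homomorphism.
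\end{theo}
\begin{proof}
Let $Y$, $H$, $\pi^t$ and $\Gamma$ be as in \eqref{eq: quotients}. Spread out $Y$, its smooth compactification and the action of $H$ over a regular finitely generated subring of $k$ in which $\ell\ell'$ is invertible. We can arrange that the compactification is smooth and proper with geometrically connected fibres, that the boundary consists of disjoint sections, and that $H$ acts freely away from the boundary. Let $s$ be a geometric point over a closed point of the base, with values in the algebraic closure of its finite residue field. Then $Y_s$ is an \'etale $H$-cover of the smooth curve $X_s=Y_s/H$. Define quotients $\pi_s^t$ and $\Gamma_s$ of $\pi_1(X_s)$ as in \eqref{eq: quotients}.

We apply Grothendieck's specialization theory for tame covers (\cite[XIII, Section 2]{SGA1}) to the $H$-equivariant tame covers of $Y$ and $Y_s$. It gives a surjection $\pi^t\to\pi_s^t$ over $H$ that maps inertia groups onto inertia groups and induces an isomorphism $\Gamma\cong\Gamma_s$. So $\rho$ comes from a dense $\ell$-adic homomorphism $\rho_s$ of $\pi_1(X_s)$ that factors through $\Gamma_s$.

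By Proposition~\ref{prop: transfer finite}, there is a dense $\ell'$-adic homomorphism $\rho'_s$ similar to $\rho_s$. It kills the wild elements in $\pi_1(Y_s)$ and so it factors through $\pi_s^t$. Let $\rho'$ be its composition with $\pi\to\pi^t\to\pi^t_s$. Then $\rho'$ is dense and agrees with $\rho$ modulo $G^o$. If $p=0$, we are done. If $p>0$, a wild element of $\pi$ maps to a pro-$p$ element of an inertia group of $\pi_s^t$, and such an element is the image of a wild element of $\pi_1(X_s)$. Thus $\rho'$ is similar to $\rho$.
\end{proof}

\section{Counting the simple factors}\label{sec: counting}

Theorem~\ref{theo: transfer} compares finite numbers of factors $G_\alpha$. In this section we show that a cohomology group decides between countably many and continuum many factors, and we then prove the main results.

\subsection{Deformations of dense homomorphisms}
Let $G$ be a semisimple algebraic group whose adjoint representation $\g$ is irreducible, and let $\rho\colon\pi\to G(C)$ be dense and $\ell$-adic. We use the notation of Section~\ref{subsec: similar} and put
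\[
h(\rho)=\dim H^1(\pi,\g),\qquad\chi_\rho=\tr\circ\Ad\circ\rho.
\]
We have $H^0(\pi,\g)=H^2(\pi,\g)=0$. By Lemma~\ref{lemma: GOS}, the number $h$ is the same for all dense $\ell$-adic or $\ell'$-adic homomorphisms similar to $\rho$.

\begin{lemma}\label{lemma: deform}\mbox{}
\begin{enumerate}[(i)]
\item If $h(\rho)=0$ and $m$ is large, every continuous homomorphism $\sigma\colon\pi\to K$ congruent to $\rho$ modulo $K_m$ is $G^o(E)$-conjugate to $\rho$.
\item If $h(\rho)>0$, then $\rho$ is a uniform limit of continuous homomorphisms $\rho_m\colon\pi\to K$ with $\chi_{\rho_m}\neq\chi_\rho$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Lambda$ be the lattice of matrices in $\g$ with entries in $\cO$. For $m$ large and $m\leq m'<2m$, the exponential map is a bijection $\ell^m\Lambda\to K_m$ and induces an isomorphism $\ell^m\Lambda/\ell^{m'}\Lambda\cong K_m/K_{m'}$. The group $H^2(\pi,\Lambda)$ is finite.

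(i) Here $H^1(\pi,\Lambda)$ is finite too. So some $\ell^e$ annihilates $H^1(\pi,\Lambda/\ell^a\Lambda)$ for all $a$. Let $m$ be large compared to $e$ and write $\sigma(g)=\exp(\ell^mc(g))\rho(g)$. Then $c$ is a cocycle modulo $\ell^{e+1}$. Hence there is a $v\in\Lambda$ with $\ell^ec(g)\equiv gv-v$ modulo $\ell^{e+1}$. The conjugate of $\sigma$ by $\exp(\ell^{m-e}v)$ is congruent to $\rho$ modulo $K_{m+1}$. We repeat this step, and the product of the conjugating elements converges.

(ii) Let $\ell^e$ annihilate $H^2(\pi,\Lambda)$. Let $m$ be large and let $\sigma\colon\pi\to K/K_m$ be a continuous homomorphism that agrees with $\rho$ modulo $K_{e+1}$. We claim that $\sigma$ agrees modulo $K_{m-e}$ with a continuous homomorphism $\pi\to K$.

The obstruction to lifting $\sigma$ to $K/K_{m+1}$ lies in $H^2(\pi,\Lambda/\ell\Lambda)$. Its image under the map induced by $\ell^e\colon\Lambda/\ell\Lambda\to\Lambda/\ell^{e+1}\Lambda$ is the obstruction to lifting $\sigma$ modulo $K_{m-e}$ to $K/K_{m+1}$. As $H^3(\pi,\Lambda)=0$, the first obstruction comes from $H^2(\pi,\Lambda)$, and so the second one vanishes. Repeating this step gives a convergent sequence and proves the claim.

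Now choose a cocycle $c\colon\pi\to\Lambda$ with non-zero class in $H^1(\pi,\g)$. The map $\exp(\ell^mc)\rho$ is a homomorphism modulo $K_{2m-1}$. By the claim, it agrees modulo $K_{2m-1-e}$ with a continuous homomorphism $\rho_m\colon\pi\to K$. Then $\rho_m\to\rho$ and
\[
\lim_{m\to\infty}\ell^{-m}\big(\chi_{\rho_m}(g)-\chi_\rho(g)\big)=\tr\big(\ad(c(g))\Ad(\rho(g))\big).
\]
Suppose that the right hand side vanishes for all $g$. A representation over the dual numbers with absolutely irreducible reduction is determined by its trace (\cite[Th\'eor\`eme 1]{Car}). So $\ad\circ\, c$ would be a coboundary in $\operatorname{End}(\g)$. This is impossible, as $\ad(\g)$ is a direct summand of the $G$-module $\operatorname{End}(\g)$. Thus $\chi_{\rho_m}\neq\chi_\rho$ for $m$ large.
\end{proof}

\begin{cor}\label{cor: dichotomy}
Let $\mathcal S$ be the set of dense $\ell$-adic homomorphisms similar to $\rho$. If $h(\rho)=0$, then $\mathcal S$ consists of at most countably many $G^o(C)$-conjugacy classes. If $h(\rho)>0$, then both $\mathcal S$ and $\{\chi_\sigma\mid\sigma\in\mathcal S\}$ have cardinality $\cc$.
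\end{cor}
\begin{proof}
All elements of $\mathcal S$ factor through the finitely generated group $\pi^t$. So $|\mathcal S|\leq\cc$. Moreover, the elements with values in a given $G(E)$ form a separable metric space under uniform convergence. If $h(\rho)=0$, conjugacy classes are open in this space by Lemma~\ref{lemma: deform}~(i). There are only countably many fields $E$, so the first claim follows.

Let $h(\rho)>0$ and let $\mathcal H\subseteq\mathcal S$ be the set of homomorphisms described in Lemma~\ref{lemma: nearby}, for a fixed large $m$. It is compact, as $\Gamma$ is finitely generated. Lemma~\ref{lemma: deform}~(ii) applies to each of its elements. So $\{\chi_\sigma\mid\sigma\in\mathcal H\}$ is a non-empty compact metric space without isolated points. It therefore has cardinality $\cc$.
\end{proof}

\subsection{Proof of the main results}
We call a marked group $\mathcal G$ \emph{elementary} if $\mathcal G^o$ is a simply connected semisimple algebraic group and $\Lie(\mathcal G^o)$ is an irreducible $\mathcal G$-module. All the $G_\alpha$ are elementary. Put
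\[
\cA_\ell(\mathcal G)=\{\alpha\in\cA_\ell\mid G_\alpha\cong\mathcal G\text{ as marked groups}\}.
\]

\begin{prop}\label{prop: count}
Let $\ell$ and $\ell'$ be odd and let $\mathcal G$ be elementary. Then $|\cA_\ell(\mathcal G)|=|\cA_{\ell'}(\mathcal G)|$. If $k=\Fp$, then also $|\cA_\ell(\mathcal G)\smallsetminus\cA_\ell^{\mathrm{ar}}|=|\cA_{\ell'}(\mathcal G)\smallsetminus\cA_{\ell'}^{\mathrm{ar}}|$.
\end{prop}
\begin{proof}
Choose an algebraic quotient $G$ of $\mathcal G$ with $G^o=\mathcal G^o$. Then $\mathcal G=G\times_{G/G^o}\pi$. A quotient map $\Pi_\ell\to\mathcal G$ of marked groups is the same as a dense $\ell$-adic homomorphism $\rho\colon\pi\to G(C)$ that lifts $\pi\to G/G^o$ and maps each wild $w$ into the image of $[w]$. We call such a $\rho$ an \emph{$\ell$-adic solution}. Any two solutions are similar, and a dense $\ell$-adic homomorphism similar to an $\ell$-adic or $\ell'$-adic solution is an $\ell$-adic solution.

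By the remark after Lemma~\ref{lemma: structure}, a solution $\rho$ factors through an isomorphism $G_\alpha\cong\mathcal G$ for a unique $\alpha=\alpha(\rho)$. Every element of $\cA_\ell(\mathcal G)$ arises in this way. Conjugate solutions give the same $\alpha$, and $\alpha(\rho)$ determines $\chi_\rho$, which is the character of $\Lie(G_\alpha^o)$.

Solutions $\rho_1,\ldots,\rho_r$ give pairwise distinct $\alpha$'s if and only if $(\rho_1,\ldots,\rho_r)$ is dense in the $r$-fold fibre product of $G$ over $G/G^o$. Applying Theorem~\ref{theo: transfer} to this fibre product, in both directions, we find that
\begin{equation}\label{eq: finite}
|\cA_\ell(\mathcal G)|\geq r\iff|\cA_{\ell'}(\mathcal G)|\geq r\qquad\text{for every integer }r\geq1.
\end{equation}
We may thus assume that both sets are non-empty. All $\ell$-adic and $\ell'$-adic solutions have the same invariant $h$. If $h=0$, both sets are at most countable by Corollary~\ref{cor: dichotomy}, and \eqref{eq: finite} shows that they have the same cardinality. If $h>0$, both have cardinality $\cc$ by the same corollary.

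Now let $k=\Fp$. If $h>0$, removing the countable sets $\cA_\ell^{\mathrm{ar}}$ and $\cA_{\ell'}^{\mathrm{ar}}$ does not change the cardinalities. Let $h=0$ and let $\rho$ be a solution. For every $m$, some $\rho^{\phi^j}$ with $j\geq1$ is congruent to $\rho$ modulo $K_m$. So $\rho$ is periodic by Lemma~\ref{lemma: deform}~(i), and $\alpha(\rho)\in\cA_\ell^{\mathrm{ar}}$ by Proposition~\ref{prop: arithmetic}. The same holds for $\ell'$, so both complements are empty.
\end{proof}

\begin{theo}\label{theo: main}
Let $\ell,\ell'\neq p$ be odd primes. Then there is an isomorphism $\Pi_\ell\cong\Pi_{\ell'}$ over $\pi$ such that the induced tensor equivalence $\Psi\colon\Loc_\ell(X)\to\Loc_{\ell'}(X)$ has properties (i), (ii) and (iii) of Theorem~\ref{theo: intro}.
\end{theo}
\begin{proof}
By Proposition~\ref{prop: count}, there is a bijection $\alpha\mapsto\alpha'$ from $\cA_\ell$ to $\cA_{\ell'}$ together with isomorphisms $G_\alpha\cong G_{\alpha'}$ of marked groups. If $k=\Fp$, we make these choices only outside $\cA^{\mathrm{ar}}_\ell$ and $\cA^{\mathrm{ar}}_{\ell'}$, and we use the isomorphism $S_\ell\cong S_{\ell'}$ of Proposition~\ref{prop: arithmetic} for the remaining factors. By \eqref{eq: product} and Proposition~\ref{prop: torus}, we obtain an isomorphism $R_\ell\cong R_{\ell'}$ of marked groups. It lifts to $\Pi_\ell\cong\Pi_{\ell'}$ by Proposition~\ref{prop: unipotent}.

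Property (i) holds because the isomorphism is over $\pi$. The character of a representation $V$ of $\Pi_\ell$ factors through $R_\ell$. So each wild element has the same trace on $V$ and $\Psi(V)$. As wild inertia groups act through finite quotients, this gives (ii). For (iii), we may extend the finite field so that the given model is a base change of $X_0$. Then $V_0$ and $V_0'$ become representations of open subgroups of $\Sigma_\ell$ and $\Sigma_{\ell'}$ that contain $S_\ell$ and $S_{\ell'}$. They correspond under Theorem~\ref{theo: Drinfeld}, by Chebotarev's density theorem. Hence $\Psi(V_0|_X)\cong V_0'|_X$.
\end{proof}

In particular, $\Psi$ preserves ranks, algebraic monodromy groups, tameness, Swan conductors and the dimensions of all cohomology groups.

For a projective curve $X$ and a connected reductive group $\check G$ over $C$, let $\operatorname{LS}^{\mathrm{restr}}_{\check G,\ell}$ be the stack of $\ell$-adic $\check G$-local systems with restricted variation (\cite[Section 1.4]{AGKRRV}).

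\begin{cor}\label{cor: Langlands}
Let $X$ be projective of genus at least one and let $\ell,\ell'\neq p$ be odd. Then $\operatorname{LS}^{\mathrm{restr}}_{\check G,\ell}\cong\operatorname{LS}^{\mathrm{restr}}_{\check G,\ell'}$ over $C$, and the categories $\operatorname{IndCoh}_{\operatorname{Nilp}}$ of these two stacks are equivalent.
\end{cor}
\begin{proof}
By definition, an $S$-point of the stack is a right t-exact symmetric monoidal functor $\operatorname{Rep}(\check G)\to\operatorname{QCoh}(S)\otimes\operatorname{QLisse}(X)$. For a curve other than $\mathbb P^1$, the category $\operatorname{QLisse}(X)$ is the left completion of the ind-completion of $D^b(\Loc_\ell(X))$ (\cite[Section 1.2 and Appendix E]{AGKRRV}). So $\Psi$ induces an isomorphism of the stacks. At a local system $\sigma$, the nilpotent cone is defined through the perfect pairing $\Ext^2(\mathbf 1,\check{\g}_\sigma)\times\Hom(\check{\g}_\sigma,\mathbf 1)\to\Ext^2(\mathbf 1,\mathbf 1)\cong C$, and $\Psi$ preserves this pairing up to a non-zero scalar.
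\end{proof}

Thus the automorphic category $\operatorname{Shv}_{\operatorname{Nilp}}(\operatorname{Bun}_G)$ is independent of the odd prime $\ell$ whenever the restricted geometric Langlands equivalence holds for $G$. That equivalence is proved in \cite{GR} in characteristic zero and, under the assumptions on $p$ made there, for $G=\Gl_n$. For general $G$, under assumptions on $p$, see the preprint \cite{OAI}.

\subsection{Future work}
The prime $\ell$ was assumed odd only in order to apply Theorem~\ref{theo: de Jong}. So de Jong's conjecture for $\ell=2$ would extend all our results to that prime.

We have not shown that $\Psi$ can be chosen to commute with Frobenius or to respect the tame part of the local monodromy. The latter would be needed to pass from local systems to constructible sheaves. Our proof also does not cover varieties of higher dimension. There $H^2(\pi,\g)$ need not vanish, and we do not know if the companion of a non-rigid local system is non-rigid.

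\end{document}
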